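\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\parthead}[1]{\bigskip\bigskip\centerline{\bf #1}\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nobreak\smallskip}
\newcommand{\state}[2]{\par\medskip\noindent{\bf #1}\ \ {\itshape #2}\par\medskip}
\begin{document}

\centerline{\LARGE\bf Urysohn widths of round spheres}
\smallskip
\centerline{\LARGE\bf and Euclidean balls}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\parthead{Abstract}

We prove that every map of the unit $m$-sphere to a polyhedron of lower dimension has a fibre of diameter at least $\arccos(-1/\lceil m/2\rceil)$, and that this is sharp. This determines the Urysohn width of the round sphere in every dimension.

We also take up the classical problem of the intermediate widths of the Euclidean $n$-ball and its boundary sphere. We find the $k$-width exactly whenever $\lfloor n/(n-k)\rfloor+1$ is a prime power, and in further cases. These include all $k<4n/5$, the case $k=n-2$, and all $k$ when $n\le16$. For the remaining cases we give bounds which agree asymptotically.

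The lower bounds come from trapping a few points of a fibre at a time in a hemisphere, and coning them off.

\parthead{Introduction and statement of results.}

A map which lowers dimension must bring distant points together, and Urysohn proposed to measure a space by how distant these points have to be (Alexandroff [1926]). The \textit{$k$-width} $\UW_k(X)$ of a compact metric space $X$ is the infimum of the numbers $w$ for which there is a continuous map from $X$ to a finite simplicial complex of dimension $\le k$, all of whose fibres have diameter $\le w$. For an $m$-manifold, the last nonzero width $\UW_{m-1}$ is often called simply the \textit{Urysohn width}.

The first spaces to try are the unit sphere, with its geodesic distance, and the Euclidean unit ball. A map of a sphere to a Euclidean space of lower dimension identifies two antipodal points, and so does every Hopf projection. But one can do better when the target is allowed to branch, and finding out how much better is an old problem. Accounts of it can be found in Gromov [1988], Gournay [2011], Akopyan, Karasev and Volovikov [2012], and Balitskiy [2021].

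Our first theorem settles it for the Urysohn width of the sphere.

\state{Theorem A.}{For every $m\ge1$,
$$\UW_{m-1}(S^m)=\arccos\left(-\frac1{\lceil m/2\rceil}\right).$$}

\noindent
Thus $S^3$ and $S^4$ both have Urysohn width $2\pi/3$. Here is how this compares with what was known.
\begin{enumerate}
\item[(1)] Shchepin [1974] showed that $\UW_k(S^m)=\pi$ exactly when $2k\le m$. See also Izydorek and Jaworowski [1995], and Volovikov and Shchepin [2005]. This gives Theorem A for $m=1$ and $2$.
\item[(2)] The Urysohn width is at least twice the filling radius (Gromov [1983]), so Katz [1983] gives $\UW_{m-1}(S^m)\ge\arccos(-1/(m+1))$. Theorem A shows that, in high dimensions, this accounts for only half of the excess over $\pi/2$.
\item[(3)] We know of no earlier determination of $\UW_k(S^m)$ for any $k$ and $m$ with $m/2<k<m$.
\end{enumerate}

Next come the other widths of the sphere.

It is convenient to write it as $S^{n-1}\subset\R^n$. Given $0\le k<n$, put $j=n-k$, and divide $n$ by $j$:
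$$n=rj+\ell,\qquad 0\le\ell<j.$$
Let $Q$ be the least prime power greater than $r$. Throughout, a prime power is a number $p^a$ with $p$ prime and $a\ge1$.

\state{Theorem B.}{For $0\le k\le n-2$,
$$\arccos\left(-\frac1{Q-1}\right)\ \le\ \UW_k(S^{n-1})\ \le\ \arccos\left(-\frac1r\right).$$
The width equals the upper bound in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $r+1$ is a prime power;
\item[\rm(ii)] $r$ is a prime power and $\ell\le1$;
\item[\rm(iii)] $j=2$.
\end{enumerate}}

The same notation serves for the ball.

\state{Theorem C.}{For $0\le k\le n-1$,
$$\sqrt{2+\frac2{Q-1}}\ \le\ \UW_k(B^n)\ \le\ \sqrt{2+\frac2r}.$$
The width equals the upper bound in cases {\rm(i)}, {\rm(ii)} and {\rm(iii)}, and also when $j=1$.}

\noindent
The two ends of the range are classical: $\UW_k(B^n)=2$ for $k<n/2$, and $\UW_{n-1}(B^n)=\sqrt{2+2/n}$. In between, to our knowledge, there were only estimates, such as those in Gournay [2011] and Balitskiy [2021]. The widths turn out to be constant over long ranges of $k$:
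$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
 &\UW_k(S^{n-1}),\ \ k\le n-2&\UW_k(B^n)\\ \hline
0\le k<n/2&\pi&2\\
n/2\le k<2n/3&2\pi/3&\sqrt3\\
2n/3\le k<3n/4&\arccos(-1/3)&\sqrt{8/3}\\
3n/4\le k<4n/5&\arccos(-1/4)&\sqrt{5/2}
\end{array}$$

\noindent\textit{\textbf{What is left open.}}
Theorems B and C do not give every width exactly. The first case they miss is $n=17$, $k=14$. However, $Q/r\to1$ as $r\to\infty$ by the prime number theorem. So, uniformly in $n$ and $k$,
$$\UW_k(S^{n-1})=\frac\pi2+\frac{1+o(1)}r\qquad\mbox{and}\qquad
\UW_k(B^n)^2=2+\frac{2+o(1)}r.$$

Our last theorem shows that real and complex projective spaces behave quite differently from spheres.

\state{Theorem D.}{Let $M$ be a closed connected Riemannian manifold on which some cup product of classes of degrees $1$ and $2$, with coefficients in a field, is nonzero and has degree greater than $k$. Then $\UW_k(M)$ is at least the injectivity radius of $M$. In particular, every nonzero width of $\R P^m$ or $\mathbb{C}P^m$, with its standard metric, equals the diameter.}

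\head{Where the method comes from.}

Our starting point is the proof by DeTurck, Gluck and Storm [2010] that Hopf projections minimize the Lipschitz constant. They show that if a fibre sits well enough inside a hemisphere to be coned off, then the Hopf invariant must vanish. The vanishing is detected by a ``mix-and-match'' formula, which rewrites the invariant as a product of two factors with disjoint supports. We follow the same plan with a different invariant.

In the theory of widths, contracting \textit{entire} fibres goes back at least to Gromov [1988]; see Kumar and Sen [2026] for a recent use. Our fibres are too large for that, since they need not lie in any hemisphere. What we do instead is to cone off a bounded number of their points at a time, and to find out how few will suffice.

The tools for this are borrowed. Joins of fibres are as in Schwarz [1961], and the use of $(\mathbb{Z}/p)^a$ and its Euler class comes from the work of \"Ozaydin [1987] and Volovikov [1996] on the topological Tverberg theorem. Our own mix-and-match formula is an elementary instance of localization in equivariant cohomology. For the upper bounds we take products of the classical map of a ball to the cone over a skeleton of a simplex.

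\parthead{PART I. THE UPPER BOUNDS.}

\head{Losing one dimension.}

For $d\ge1$, let $W_d$ be the hyperplane in $\R^{d+1}$ on which the coordinates sum to zero. Let $v_0,\dots,v_d$ be the orthogonal projections to $W_d$ of the standard basis vectors. The angle between any two of them has cosine $-1/d$.

Given $x\in W_d$, let $x_i$ be a largest coordinate, let $\lambda\ge0$ be its excess over the largest of the other coordinates, and put
$$g(x)=x-\lambda v_i.$$
The index $i$ is ambiguous only when $\lambda=0$, so $g$ is well defined and continuous. Its image consists of the points whose largest coordinate occurs at least twice. This is a finite union of polyhedral cones of dimension $d-1$.

Suppose $g(x)=g(x')=y$. Then $x=y+\lambda v_i$ and $x'=y+\lambda'v_{i'}$, where $y_i$ and $y_{i'}$ are largest coordinates of $y$. Hence $\langle y,v_i\rangle=y_i\ge0$, and likewise for $i'$. It follows that $|x|\ge|\lambda v_i|$, that $|x'|\ge|\lambda'v_{i'}|$, and that
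\begin{equation}\label{block}
\langle x,x'\rangle\ \ge\ \langle\lambda v_i,\lambda'v_{i'}\rangle\ \ge\ -\frac1d\,|x|\,|x'|.
\end{equation}

\head{Losing $j$ dimensions.}

Since $n\ge rj$, we can split $\R^n$ into $j$ orthogonal subspaces, each of dimension at least $r$. Identify each with some $W_d$, and apply $g$ in all of them at once. The image of $B^n$ lies in a compact polyhedron of dimension $n-j=k$.

If $x$ and $x'$ lie in the same fibre, with components $x^{(i)}$ and $x'^{(i)}$, then \eqref{block} and the Cauchy--Schwarz inequality give
$$\langle x,x'\rangle\ \ge\ -\frac1r\sum_{i=1}^j|x^{(i)}|\,|x'^{(i)}|\ \ge\ -\frac1r\,|x|\,|x'|.$$
On $S^{n-1}$ the fibres therefore have diameter $\le\arccos(-1/r)$, and on $B^n$ they have diameter $\le\sqrt{2+2/r}$.

These are the upper bounds in Theorems B and C. Taking $n=m+1$ and $j=2$, so that $r=\lceil m/2\rceil$, we get the upper bound in Theorem A.

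\medskip\noindent\textbf{Example.}\ \ This construction maps $S^3$ to a product of two tripods. To see the fibre over the centre, mark three equally spaced points on each of two orthogonal great circles, and join the first three to the second three by nine quarter circles. The diameter of this graph is $2\pi/3$.

\parthead{PART II. PROOF OF THEOREM A.}

\head{Tame sets.}

Borrowing a word from Bieri and Groves [1982], we call a subset of $S^{n-1}$ \textit{$h$-tame} if any $h$ or fewer of its points lie in an open hemisphere. Equivalently, a linear combination of $h$ of its points, with coefficients that are nonnegative and not all zero, never vanishes. Repeated points are allowed.

\state{Lemma E.}{For $h\ge2$, a subset of $S^{n-1}$ of diameter less than $\arccos(-1/(h-1))$ is $h$-tame.}

\noindent\textit{Proof.}\ \ Consider such a combination of $x_1,\dots,x_h$. We may assume that at least two coefficients $\lambda_i$ are positive. Then
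$$\Bigl|\sum_i\lambda_ix_i\Bigr|^2>\sum_i\lambda_i^2-\frac1{h-1}\sum_{i\ne i'}\lambda_i\lambda_{i'}
=\frac1{h-1}\sum_{i<i'}(\lambda_i-\lambda_{i'})^2\ge0.\qquad\square$$

\head{Statement of the Covering Lemma.}

The \textit{multiplicity} of a cover is the largest number of its members with a common point.

If $\UW_k(X)<w$, then $X$ has a finite open cover of multiplicity $\le k+1$ by sets of diameter $<w$. Indeed, take a map to a $k$-complex with fibres of diameter $<w$. By compactness, each point of the complex has a neighborhood whose inverse image has diameter $<w$. Subdivide finely, and pull back the open stars of the vertices.

All our lower bounds for spheres will therefore follow from Lemma E and the next statement.

\state{Covering Lemma.}{Let $0\le k\le n-2$, let $q$ be either $1$ or a prime power, and let $t\ge0$ be an integer with
$$q(n-k)+2t>n.$$
Then $S^{n-1}$ has no finite cover of multiplicity $\le k+1$ by $(q+t)$-tame open sets. Consequently
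$$\UW_k(S^{n-1})\ge\arccos\left(-\frac1{q+t-1}\right).$$}

Theorem A needs only the case $q=1$, which we prove in this part. We first make the members of the cover connected, then choose $t$ points from them continuously, and finally cone to the chosen points.

\head{Step 1. Making the members of the cover connected.}

\state{Lemma F.}{Let $X$ be a compact manifold, possibly with boundary, with a finite open cover of multiplicity $\le k+1$. Then there are a finite simplicial complex $K$ of dimension $\le k$, a map $f\colon X\to K$, and a nonempty path-connected open set $V_v\subset X$ for each vertex $v$ of $K$, such that:
\begin{enumerate}
\item[\rm(a)] each $V_v$ lies in a member of the cover;
\item[\rm(b)] the sets $V_v$ at the vertices of any simplex are totally ordered by inclusion;
\item[\rm(c)] if $f(x)$ lies in the open star of $v$, then $x\in V_v$.
\end{enumerate}}

\noindent\textit{Proof.}\ \ Let $\{\lambda_i\}$ be a partition of unity with supports in the members $U_i$ of the cover. For a nonempty set $I$ of indices, put $U_I=\bigcap_{i\in I}U_i$ and
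$$\mu_I=|I|\,\max\Bigl(0,\ \min_{i\in I}\lambda_i-\max_{i\notin I}\lambda_i\Bigr),$$
where an empty maximum is $0$. Listing the numbers $\lambda_i(x)$ in decreasing order, we see that $\sum_I\mu_I(x)=1$, and that the sets $I$ with $\mu_I(x)>0$ form a chain. The support of $\mu_I$ is a compact subset of $U_I$, so it meets only finitely many components of $U_I$.

The vertices of $K$ are the pairs $v=(I,C)$, where $C$ is one of these components, and we put $V_v=C$. Vertices $(I_0,C_0),\dots,(I_l,C_l)$ span a simplex when
$$I_0\subsetneq\dots\subsetneq I_l\qquad\mbox{and}\qquad C_0\supset\dots\supset C_l.$$
Since $1\le|I|\le k+1$ at every vertex, $\dim K\le k$.

Let $\mu_v$ equal $\mu_I$ on $C$ and $0$ elsewhere. These functions are continuous, and we take them as the barycentric coordinates of $f$. Then (a), (b) and (c) hold by construction.\hfill$\square$

For a closed simplex $\tau$ of $K$, let $V_\tau$ be the largest of the sets at its vertices. It is path-connected and lies in a member of the cover, and
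$$\tau'\subset\tau\ \Longrightarrow\ V_{\tau'}\subset V_\tau,\qquad\qquad f^{-1}(\tau)\subset V_\tau.$$

\head{Step 2. Choosing $t$ points continuously.}

Write $X^{*t}$ for the join of $t$ copies of $X$, the space of formal convex combinations of $t$ points of $X$. Write $K^{(l)}$ for the $l$-skeleton of $K$.

\state{Lemma G.}{For each $t\ge1$, there is a map $K^{(2t-1)}\to X^{*t}$ which takes each simplex $\tau$ into $V_\tau^{*t}$.}

\noindent\textit{Proof.}\ \ A join of $t$ nonempty path-connected spaces is $(2t-2)$-connected (Milnor [1956], Lemma 2.3). Build the map one skeleton at a time. The boundary of a simplex $\tau$ of dimension $\le2t-1$ has already been mapped into $V_\tau^{*t}$, and so the map extends over $\tau$.\hfill$\square$

When $X=S^{n-1}$, we can turn formal convex combinations into actual ones. This gives a map
$$c\colon K^{(2t-1)}\to\R^n$$
such that, for $y\in\tau$, the vector $c(y)$ is a convex combination of $t$ points of $V_\tau$.

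\head{Step 3. Coning off.}

Suppose the Covering Lemma fails for $q=1$, and apply Lemma F to the offending cover. Every $V_\tau$ is then $(t+1)$-tame. The inequality $n-k+2t>n$ says that $k\le2t-1$, so $c$ is defined on all of $K$. By tameness it never vanishes.

Consider the homotopy
$$(1-\lambda)\,x+\lambda\,c(f(x)),\qquad x\in S^{n-1},\quad0\le\lambda\le1.$$
If $f(x)\in\tau$, this vector is a convex combination of $t+1$ points of $V_\tau$, so it is not zero either.

Thus the inclusion $S^{n-1}\to\R^n-0$ is homotopic to a map which factors through $K$. That is impossible, since the inclusion is nonzero on $H_{n-1}$, while $\dim K\le n-2$. This proves the Covering Lemma for $q=1$.

Now take $n=m+1$, $k=m-1$ and $t=\lceil m/2\rceil$. Since $2+2t>m+1$, we get $\UW_{m-1}(S^m)\ge\arccos(-1/t)$. Together with Part I, this proves Theorem A.

\parthead{PART III. PROOF OF THEOREM B.}

\head{Reduction to the Covering Lemma.}

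Since $Qj\ge(r+1)j>n$, the choice $q=Q$, $t=0$ gives the lower bound in Theorem B. In case (i) we have $Q=r+1$, and the two bounds coincide. In case (ii) we have $rj+2>n$, and the choice $q=r$, $t=1$ gives $\UW_k(S^{n-1})\ge\arccos(-1/r)$. Case (iii) is Theorem A.

It remains to prove the Covering Lemma for $q=p^a$.

\head{Plan of the proof.}

Suppose it fails, and take $f\colon S^{n-1}\to K$ from Lemma F, with every $V_\tau$ now $(q+t)$-tame. We will write down equations which say that $q$ weighted points lie in one fibre and sum to zero. By tameness, these equations have a relative Euler class.

In Step 1 we show that this class is nonzero. In Step 2 we put the equations in general position. In Step 3 we cone off their remaining solutions with $t$ more points, and conclude that the class is zero after all.

All cohomology in this part has coefficients in $\F_p$.

\head{The cones over the fibres.}

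Embed $K$ as a linear simplicial complex in $\R^s$, with $s\ge n+2$. Let
$$Y=\{(f(x),\lambda x):x\in S^{n-1},\ 0\le\lambda\le1\}\ \cup\ (K\times0)\ \subset\ K\times B^n.$$
This is the mapping cylinder of $f$. Let $\partial Y\cong S^{n-1}$ be the end where $\lambda=1$, and denote the two projections by
$$\pi\colon Y\to K\qquad\mbox{and}\qquad\varphi\colon(Y,\partial Y)\to(B^n,S^{n-1}).$$
Since $Y\simeq K$ and $\dim K\le n-2$, the exact sequence of the pair shows that $H^i(Y,\partial Y)=0$ for $i>n$, and that $\varphi$ induces an isomorphism on $H^n$.

Let $P=Y^q$, and let $\partial P$ consist of the $q$-tuples with at least one entry in $\partial Y$. By the K\"unneth formula,
\begin{equation}\label{top}
H^i(P,\partial P)=0\ \mbox{ for }i>qn,\qquad H^{qn}(P,\partial P)\cong\F_p,
\end{equation}
and $\varphi^q$ pulls back a generator of $H^{qn}(\R^{qn},\R^{qn}-0)$ to a generator.

\head{Euler classes.}

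Let $G=(\mathbb{Z}/p)^a$. We index $q$-tuples by the elements of $G$, so that $G$ acts on $P$ and on $K^q$ by permuting entries. Let $E$ be a free $G$-complex, and let $L$ be a real representation of $G$. The vector bundle $E\times_GL$ is orientable over $\F_p$, because either $p=2$ or $G$ has odd order.

Suppose $A\colon E\times P\to L$ is an equivariant map with no zeros on $E\times\partial P$. We call such a map \textit{admissible}. Pulling back the Thom class gives its relative Euler class
$$[A]\in H^{\dim L}(E\times_GP,\ E\times_G\partial P).$$
We use three standard properties.
\begin{itemize}
\item $[A]$ is unchanged by a homotopy through admissible maps.
\item $[A]=0$ if $A$ has no zeros at all.
\item If $L'$ is another representation, with Euler class $e(L')\in H^*(E/G)$, then the map $(A,0)$ into $L\oplus L'$ has class $\pm\,e(L')\,[A]$.
\end{itemize}

We can also integrate over the fibre $P$. By \eqref{top}, the top row of the Serre spectral sequence of $(E\times_GP,\,E\times_G\partial P)\to E/G$ is row $qn$. Its coefficients are constant, since a $p$-group acts trivially on $\F_p$. The edge homomorphism to this row is a map
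$$\int\colon\ H^{i+qn}(E\times_GP,\ E\times_G\partial P)\to H^i(E/G).$$
It is natural in $E$ and, up to sign, linear over $H^*(E/G)$. For $i=0$ it is restriction to the fibre.

Finally, let $W\subset\R^G$ be the representation on vectors with coordinate sum zero, and let $e\in H^{q-1}(BG)$ be its Euler class. The representation $W$ is a sum of nontrivial characters, real if $p=2$ and complex if $p$ is odd. Their Euler classes are nonzero linear forms in a polynomial subring $\F_p[x_1,\dots,x_a]$ of $H^*(BG)$. Hence \textit{no power of $e$ is zero}. This is the reason for asking $q$ to be a prime power.

\head{Step 1. A mix-and-match formula.}

For $z=(z_g)\in P$, define
\begin{align*}
\Phi(z)&=\sum_g\varphi(z_g)\ \in\ \R^n,\\
\chi(z)&=\Bigl(\varphi(z_g)-\frac1q\sum_h\varphi(z_h)\Bigr)_{g\in G}\ \in\ W^{\oplus n},\\
\psi(z)&=\Bigl(\pi(z_g)-\frac1q\sum_h\pi(z_h)\Bigr)_{g\in G}\ \in\ W^{\oplus s}.
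\end{align*}
These maps are equivariant, with $G$ acting trivially on $\R^n$. We regard them as maps on $EG\times P$ which ignore the first factor.

The pair $(\Phi,\chi)$ is $\varphi^q$ followed by a linear isomorphism. So it is admissible, and by \eqref{top} its class $\beta$ satisfies $\int\beta\ne0$ in $H^0(BG)$.

The pair $(\Phi,\psi)$ is admissible too. For if $\psi(z)=0$, then $\Phi(z)$ is a nonnegative combination of at most $q$ points from one fibre of $f$. If also $z\in\partial P$, one coefficient equals $1$, and tameness gives $\Phi(z)\ne0$. Let $\alpha$ be the class of this pair. Its degree is
$$n+s(q-1)=qn+N,\qquad\mbox{where}\quad N=(s-n)(q-1).$$

Now mix the two, and consider the triple $(\Phi,\chi,\psi)$. It stays admissible if we scale $\chi$ down to zero, and also if instead we scale $\psi$ down to zero. Computing its class both ways, we get
$$e^n\,\alpha=\pm\,e^s\,\beta.$$
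Hence $e^n\int\alpha=\pm\,e^s\int\beta\ne0$, and so $\int\alpha$ is a nonzero element of $H^N(BG)$.

From now on, let $E\subset EG$ be the join of $N+1$ copies of $G$. This is a finite free $G$-complex of dimension $N$, and it is $(N-1)$-connected. So $H^N(BG)\to H^N(E/G)$ is injective. By naturality of integration,
\begin{equation}\label{nonzero}
\mbox{the class of $(\Phi,\psi)$ on $E\times P$ is not zero.}
\end{equation}

\head{Step 2. General position.}

The map $\psi$ factors through $K^q$, where it vanishes exactly on the diagonal. We use the same letter for the map on $K^q$. Before perturbing it, we check that there is room to do so.

For each simplex $\tau$, the compact set $f(S^{n-1}-V_\tau)$ misses $\tau$. So there is a $\delta>0$ such that, for every $\tau$, the point $x$ lies in $V_\tau$ whenever $f(x)$ is within $\delta$ of $\tau$.

Fix a retraction to $K$ of a neighborhood of $K$ in $\R^s$. For $y=(y_g)\in K^q$, let $\rho(y)$ be the image of the mean $\frac1q\sum y_g$ under this retraction. Choose $\varepsilon>0$ so small that, whenever $|\psi(y)|\le\varepsilon$, the point $\rho(y)$ is defined and lies within $\delta$ of every $y_g$. Then $\rho$ is $G$-invariant, and
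\begin{equation}\label{room}
|\psi(y)|\le\varepsilon\ \mbox{ and }\ \rho(y)\in\tau\quad\Longrightarrow\quad f^{-1}(y_g)\subset V_\tau\ \mbox{ for all }g.
\end{equation}

Let $T=E\times K^q$. It is a complex of convex cells, of dimension $\le N+qk$, on which $G$ acts freely. The map $\psi$ is affine on each cell. In the barycentric subdivision of $T$, the vertices of any simplex lie in distinct $G$-orbits.

Move the value of $\psi$ slightly at one vertex of each orbit, and extend equivariantly and linearly. This gives an equivariant map
$$\psi'\colon T\to W^{\oplus s},\qquad|\psi'-\psi|\le\varepsilon.$$
The values at the vertices of a simplex vary independently. So for a generic choice, any $s(q-1)$ or fewer of them are linearly independent. The zero set $Z$ of $\psi'$ is then a compact invariant polyhedron with
\begin{equation}\label{dim}
\dim Z\ \le\ N+qk-s(q-1)\ =\ n-q(n-k)\ \le\ 2t-1.
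\end{equation}

We regard maps on $T$ as maps on $E\times P$, by way of $\pi^q$. The straight-line homotopy from $(\Phi,\psi)$ to $(\Phi,\psi')$ is then admissible. Indeed, where its second component vanishes we have $|\psi|\le\varepsilon$. By \eqref{room}, $\Phi$ is there a nonnegative combination of at most $q$ points of a single $V_\tau$, and on $E\times\partial P$ one coefficient equals $1$.

If $t=0$, then $Z$ is empty by \eqref{dim}. So $(\Phi,\psi')$ has no zeros, which already contradicts \eqref{nonzero}.

\head{Step 3. Coning off the remaining zeros.}

Suppose $t\ge1$. On $Z$ we have $|\psi|\le\varepsilon$, so $\rho$ gives a map $Z/G\to K$. Triangulate the compact polyhedron $Z/G$ finely, and let $\rho'$ be a simplicial approximation to this map. Then $\rho'$ takes values in $K^{(2t-1)}$, by \eqref{dim}. Moreover, each of its values lies in every closed simplex which contains the corresponding value of $\rho$.

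Now take the map $c\colon K^{(2t-1)}\to\R^n$ from Part II. By the Tietze theorem, $c\circ\rho'$ extends over $T/G$, and so gives an invariant map $\sigma\colon T\to\R^n$. At a point of $Z$ where $\rho\in\tau$, the vector $\sigma$ is a convex combination of $t$ points of $V_\tau$. In particular, $\sigma$ has no zeros on $Z$.

Consider the equivariant maps
$$(\Phi+\lambda\sigma,\ \psi'),\qquad\lambda\ge0.$$
Where $\psi'=0$, property \eqref{room} shows that the first component is a nonnegative combination of at most $q+t$ points of a single $V_\tau$. On $E\times\partial P$ one coefficient equals $1$. Since $V_\tau$ is $(q+t)$-tame, all these maps are admissible.

But $|\Phi|\le q$ everywhere. So once $\lambda\min_Z|\sigma|>q$, the map has no zeros at all, and its class vanishes. This contradicts \eqref{nonzero}.

The Covering Lemma is proved, and so is Theorem B.

\parthead{PART IV. PROOF OF THEOREM C.}

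The upper bound was obtained in Part I.

\head{The widths with $k\le n-2$.}

Restrict any map of $B^n$ to the boundary sphere. Two points of the sphere at geodesic distance $\arccos(-1/h)$ are at Euclidean distance $\sqrt{2+2/h}$. So the lower bound, and the equality in cases (i), (ii) and (iii), follow from Theorem B.

\head{The last width.}

For completeness we include the classical case $k=n-1$, where $r=n$.

Suppose $\UW_{n-1}(B^n)<\sqrt{2+2/n}$. Lemma F gives a map $f\colon B^n\to K$ with $\dim K\le n-1$, and sets $V_v$ of diameter $<\sqrt{2+2/n}$.

By Lemma E, the closure of $V_v\cap S^{n-1}$ is $(n+1)$-tame. By Carath\'eodory's theorem its convex hull misses the origin. So there is a vector $c(v)$ which has positive inner product with all its points. Extend $c$ linearly over the simplices of $K$.

By property (c) of Lemma F, $\langle c(f(x)),x\rangle>0$ for all $x\in S^{n-1}$. Hence $c\circ f$ has degree one about the origin, and its image contains a neighborhood of the origin. But $c(K)$ is a finite union of convex sets of dimension $\le n-1$. This contradiction finishes the proof of Theorem C.

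\parthead{PART V. PROOF OF THEOREM D.}

We repeat the argument of Part II with $t=2$, and with minimizing geodesics in place of straight lines.

Suppose $\UW_k(M)$ is less than the injectivity radius. Lemma F gives $f\colon M\to K$, with every $V_\tau$ of diameter less than that radius. Any two points of $V_\tau$ are joined in $M$ by a unique minimizing geodesic, which depends continuously on them. So we have mutually compatible maps
$$V_\tau*V_\tau\to M,$$
each of which restricts to the inclusion on the first copy of $V_\tau$.

Let $h\colon K^{(3)}\to M*M$ be the map of Lemma G, and let $c\colon K^{(3)}\to M$ be its composition with these maps.

Triangulate $M$ so finely that $f$ takes the closed star of each vertex into the open star of a vertex of $K$. This defines a simplicial approximation $f'$ to $f$. By property (c) of Lemma F, $\eta\subset V_{f'(\eta)}$ for every simplex $\eta$ of $M$.

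We now have two maps $M^{(2)}\to M*M$: the inclusion into the first copy of $M$, and $h\circ f'$. Both take each simplex $\eta$ into the $2$-connected space $V_{f'(\eta)}*V_{f'(\eta)}$. Working one skeleton at a time, we join them by a homotopy with the same property. Passing to $M$, we see that $c\circ f'$ is homotopic on $M^{(2)}$ to the inclusion.

Let $\omega$ be a cohomology class on $M$ of degree $1$ or $2$. In these degrees $K$ and $K^{(3)}$ have the same cohomology, so $c^*\omega$ extends to a class $\omega'$ on $K$. The classes $f'^*\omega'$ and $\omega$ agree on $M^{(2)}$, and therefore on $M$.

Thus every class of degree $1$ or $2$ is pulled back from $K$, and any product of such classes of degree greater than $k$ vanishes. This contradicts the hypothesis.

For $\R P^m$ with coefficients $\F_2$, and for $\mathbb{C}P^m$, the top cohomology class is a power of a class of degree $1$ or $2$, and the injectivity radius equals the diameter. Since no width exceeds the diameter, Theorem D follows.

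\parthead{REFERENCES}

\begin{description}
\item[1926] Paul Alexandroff, \textit{Notes suppl\'ementaires au ``M\'emoire sur les multiplicit\'es Cantoriennes'', r\'edig\'ees d'apr\`es les papiers posthumes de Paul Urysohn}, Fund.\ Math.\ \textbf{8}, 352--359.

\item[1956] John Milnor, \textit{Construction of universal bundles, II}, Ann.\ of Math.\ \textbf{63}, 430--436.

\item[1961] A.\,S.\ Schwarz, \textit{The genus of a fibre space}, Trudy Moskov.\ Mat.\ Obshch.\ \textbf{10}, 217--272.

\item[1974] E.\,V.\ Shchepin, \textit{On a problem of L.\,A.\ Tumarkin}, Soviet Math.\ Dokl.\ \textbf{15}, 1024--1026.

\item[1982] Robert Bieri and J.\,R.\,J.\ Groves, \textit{Metabelian groups of type $(FP)_\infty$ are virtually of type $(FP)$}, Proc.\ London Math.\ Soc.\ \textbf{45}, 365--384.

\item[1983] Mikhael Gromov, \textit{Filling Riemannian manifolds}, J.\ Diff.\ Geom.\ \textbf{18}, 1--147.

\item[1983] Mikhail Katz, \textit{The filling radius of two-point homogeneous spaces}, J.\ Diff.\ Geom.\ \textbf{18}, 505--511.

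\item[1987] Murad \"Ozaydin, \textit{Equivariant maps for the symmetric group}, preprint, University of Wisconsin--Madison.

\item[1988] Mikhael Gromov, \textit{Width and related invariants of Riemannian manifolds}, Ast\'erisque \textbf{163--164}, 93--109.

\item[1995] Marek Izydorek and Jan Jaworowski, \textit{Antipodal coincidence for maps of spheres into complexes}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{123}, 1947--1950.

\item[1996] A.\,Yu.\ Volovikov, \textit{On a topological generalization of the Tverberg theorem}, Math.\ Notes \textbf{59}, 324--326.

\item[2005] A.\,Yu.\ Volovikov and E.\,V.\ Shchepin, \textit{Antipodes and embeddings}, Sb.\ Math.\ \textbf{196}, 1--28.

\item[2010] Dennis DeTurck, Herman Gluck and Peter A.\ Storm, \textit{Lipschitz minimality of Hopf fibrations and Hopf vector fields}, arXiv:1009.5439.

\item[2011] Antoine Gournay, \textit{Width of $\ell^p$ balls}, Houston J.\ Math.\ \textbf{37}, 1227--1248.

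\item[2012] Arseniy Akopyan, Roman Karasev and Alexey Volovikov, \textit{Borsuk--Ulam type theorems for metric spaces}, arXiv:1209.1249.

\item[2021] Alexey Balitskiy, \textit{Bounds on Urysohn width}, Ph.D.\ thesis, Massachusetts Institute of Technology.

\item[2026] Aditya Kumar and Balarka Sen, \textit{Urysohn width and macroscopic scalar curvature}, arXiv:2601.14669.
\end{description}

\end{document}
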